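\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\db}{\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thomson}{Thomson's theorem}
\newtheorem*{ars}{Aleman--Richter--Sundberg theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[A Szeg\H{o} theorem for planar measures]{A Szeg\H{o} theorem for planar measures and the splitting problem for general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

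\begin{document}

\begin{abstract}
We estimate the infimum of $\int |p|^t d\mu$ over polynomials with $p(\lambda)=1$, where $\mu$ is a measure in the plane. We prove a duality theorem which bounds it from both sides by powers of $e^{-\E}$, where $\E$ is the least entropy, relative to $\mu$, of a Jensen measure for $\lambda$. The theorem applies to every Frostman measure of exponent $s>1$ when $t<s$, and this range is sharp. It applies also to every H\"older continuous density when $t=2$, and an arbitrary weight on a surrounding circle may be added. For all these measures we identify the pieces of Thomson's decomposition of $\Po^t(\mu)$. In particular, we solve the splitting problem with no assumption of radial symmetry or on the rate of decay of the weight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A classical extremal problem}
Let $\D$ be the unit disk, $\T$ its boundary, and $m$ the normalized arclength on $\T$. We write $|E|=m(E)$. Szeg\H{o}'s theorem states that for a non-negative $w\in\LL^1(m)$ and $0<t<\infty$ we have
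\begin{equation}\label{E:Szego}
\inf_{p(0)=1}\int_\T |p|^t w\,dm=\exp\int_\T\log w\,dm,
\end{equation}
where $p$ runs over the analytic polynomials. Thus one logarithmic integral decides whether the polynomials are dense in $\LL^t(w\,dm)$.

For a measure in the plane and $t\ge1$, Thomson \cite{Th91} proved that density fails exactly when there are analytic bounded point evaluations. His theorem does not say which measures have them, or where they are located. These questions have been answered for special classes of measures, most recently by Bergqvist and Malman \cite{BM} for radial weights of subexponential decay. In this article we answer them for general measures of dimension greater than one, by means of a planar version of \eqref{E:Szego}.

\subsection{Primal problem}
We consider non-zero finite measures of the form
\begin{equation}\label{E:Mu}
d\mu=d\nu+w\,dm,
\end{equation}
where $\nu$ lives on $\D$ and $w\in\LL^1(m)$ is an arbitrary non-negative function. A compactly supported measure in the plane takes this form, with $w=0$, after a dilation. For $\lambda\in\D$ and $0<t<\infty$, our primal problem is to estimate the Christoffel function
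\[
\Ch_t(\mu,\lambda):=\inf\Big\{\int|p|^t\,d\mu:\ p\text{ a polynomial},\ p(\lambda)=1\Big\}.
\]
The point $\lambda$ is a \emph{bounded point evaluation} if $\Ch_t(\mu,\lambda)>0$.

The admissible exponents $t$ will depend on how strongly $\nu$ can concentrate. Below, $dA$ is the area measure, $D(z,r)$ is the open disk of center $z$ and radius $r$, and $\delta(z):=1-|z|$.

\begin{defn}\label{D:Order}
Let $s>1$. We say that $\nu$ has \emph{order} $s$ in the following cases.
\begin{enumerate}[(i)]
\item $s\le2$, and $\nu(D(z,r))\le Cr^s$ for all disks.
\item $s>2$, and $d\nu=g\,\delta^{-\beta}dA$, where $0\le\beta<1$ and $g\ge0$ is a bounded Borel function such that, for some $c,K>0$ and all $z,\zeta\in\D$,
\[
g(\zeta)\ge c\big(\delta(z)g(z)\big)^K\quad\text{whenever}\quad|\zeta-z|\le c\,\delta(z)g(z)^{1/(s-2)}.
\]
\end{enumerate}
\end{defn}

Every bounded measurable density gives a measure of order $2$. A density which is H\"older continuous with exponent $\gamma$, or is the $\gamma$-th power of a Lipschitz function, gives order $2+\gamma$. The weights $\delta^{a-1}$, $\exp(-\delta^{-a})$ and $\exp(-\exp\delta^{-a})$, with $a>0$, give every order $s>2$.

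\subsection{Dual problem}
Let $\Su$ be the cone of functions which are smooth and subharmonic in a neighbourhood of $\cD$. A probability measure $\omega$ on $\cD$ is a \emph{Jensen measure} for $\lambda\in\D$ if
\[
u(\lambda)\le\int u\,d\omega,\qquad u\in\Su.
\]
By approximation, the inequality extends to subharmonic functions continuous in $\cD$, and to $\log|p|$. The main examples are the harmonic measures $\omega_\Omega$ of domains $\Omega\subset\D$ containing $\lambda$. The relative entropy of $\omega$ is
\[
H(\omega|\mu):=\int\log\frac{d\omega}{d\mu}\,d\omega
\]
if $\omega\ll\mu$, and is $+\infty$ otherwise. We let $\J(\mu,\lambda)$ be the set of Jensen measures for $\lambda$ with $H(\omega|\mu)<\infty$, and we put
\[
\J(\mu):=\bigcup_{\lambda\in\D}\J(\mu,\lambda),\qquad \E(\mu,\lambda):=\inf_{\omega\in\J(\mu,\lambda)}H(\omega|\mu),
\]
with $\inf\emptyset=\infty$. The only Jensen measure for $0$ which lives on $\T$ is $m$, so \eqref{E:Szego} says that $\Ch_t(\mu,0)=e^{-\E(\mu,0)}$ when $\nu=0$.

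\subsection{Duality theorem}
Our main result extends this relation to the plane.

\begin{thm}\label{T:Duality}
Let $\mu$ be as in \eqref{E:Mu}, let $\nu$ have order $s>1$, and let $0<t<s$. Then
\[
e^{-\E(\mu,\lambda)}\le\Ch_t(\mu,\lambda)\le Ce^{-\kappa\E(\mu,\lambda)},\qquad\lambda\in\D,
\]
with constants $C,\kappa>0$ which are locally uniform in $\lambda$. If $s\le2$, then any positive $\kappa<1-t/s$ may be used. In particular, $\lambda$ is a bounded point evaluation if and only if it has a Jensen measure of finite entropy relative to $\mu$.
\end{thm}

Some restriction on $\nu$ is needed, since Thomson \cite{Th95} showed that the set of bounded point evaluations may vary with $t$. Theorem~\ref{T:Duality} says that it does not vary below the order of the measure. The next result shows that it can change exactly at the order.

\begin{thm}\label{T:Sharp}
For every $s>1$ there is a measure $\nu$ of order $s$ with $\Ch_s(\nu,0)>0$ and $\E(\nu,0)=\infty$. For $s=2$, it can be taken to be the area measure on an open set.
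\end{thm}

So in the Hilbert space case $t=2$ the criterion holds for all H\"older continuous densities, but not for all bounded ones. We leave open whether there is an analogous theorem for $t<s\le1$.

The proof of Theorem~\ref{T:Duality} has two parts. The first identifies $\E$ with an extremal quantity for subharmonic functions. It is a variant of Edwards' duality \cite{Ed}, which Koosis \cite{Ko} used in the Beurling--Malliavin theory. Jensen measures and entropy also appear together in the work of Hou and Yang \cite{HY} on the Fock space. The second part replaces a subharmonic function by an analytic one. For bounded densities and $w=0$, the Ohsawa--Takegoshi theorem \cite{OT} would suffice. We use instead the maximum principle approach to the $\db$-equation, which is due to Berndtsson \cite{Be92,Be96}. The additional ingredient is a decomposition into level sets, which yields an estimate of Ohsawa--Takegoshi type against every Frostman measure (Proposition~\ref{P:Key}(c)).

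\subsection{Application to the splitting problem}

\subsubsection{$\Po^t(\mu)$-spaces}
Let $\Po^t(\mu)$ be the closure of the polynomials in $\LL^t(\mu)$. For $t\ge1$, Thomson \cite{Th91} established the decomposition
\begin{equation}\label{E:Thomson}
\Po^t(\mu)=\LL^t(\mu|B_0)\oplus\bigoplus_{j\ge1}\Po^t(\mu|B_j),
\end{equation}
where the sets $B_j$ partition the support of $\mu$, and the summands with $j\ge1$ are irreducible spaces of analytic functions. The space is said to \emph{split} if $\Po^t(\mu)=\Po^t(\nu)\oplus\LL^t(w\,dm)$, that is, if it contains $\LL^t(w\,dm)$. The splitting problem, discussed by Kriete in \cite{HKN}, asks for which pairs $(\nu,w)$ this happens.

\subsubsection{Results for radial weights}
For $d\nu=G(1-|z|)\,dA$ with regular $G$, three regimes have been treated, by different methods. If $\log\log(1/G)$ is not integrable near $0$, then Volberg's theorem \cite{Vo} shows that splitting is equivalent to $\int_\T\log w\,dm=-\infty$. If it is integrable, and $G$ decays at least exponentially, then the integral has to diverge on every arc. This was conjectured by Kriete and MacCluer \cite{KM} and proved by Malman \cite{Ma1}. For slower decay, arcs are replaced by generalized Carleson sets of positive measure. This is due to Khrushchev \cite{Kh} when $w$ is an indicator function, and to Bergqvist and Malman \cite{BM} in general. In the last regime, Malman has since computed the whole decomposition \eqref{E:Thomson} in \cite{Ma2}, and removed a Dini condition from the necessity part in \cite{Ma3}. The identification of the pieces for a general planar measure is mentioned in \cite{Ma2} as lying beyond the scope of that work.

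\subsubsection{Solution for general measures}
We identify the pieces for all the measures in Theorem~\ref{T:Duality}.

\begin{thm}\label{T:Pieces}
Let $\mu$ be as in \eqref{E:Mu}, let $\nu$ have order $s>1$, and let $0<t<s$. For every Borel set $F\subset\cD$,
\begin{enumerate}[(i)]
\item $\LL^t(\mu|F)\subset\Po^t(\mu)$ if and only if $\omega(F)=0$ for all $\omega\in\J(\mu)$,
\item $1_F\in\Po^t(\mu)$ if and only if $\omega(F)\in\{0,1\}$ for all $\omega\in\J(\mu)$.
\end{enumerate}
\end{thm}

Taking $F=\T$ and $F=\cD$, we obtain the following.

\begin{cor}
Under the same assumptions, $\Po^t(\mu)$ splits if and only if no Jensen measure of finite entropy charges $\T$. The polynomials are dense in $\LL^t(\mu)$ if and only if there is no Jensen measure of finite entropy at all. The decomposition \eqref{E:Thomson} holds, with the same sets $B_j$, for all $t\in(0,s)$, including $t<1$.
\end{cor}

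\subsubsection{Harmonic measure}
For continuous weights the criterion becomes a Szeg\H{o} condition along boundaries of subdomains. If $d\nu=g\,\delta^{-\beta}dA$ is as in Definition~\ref{D:Order}(ii), we set
\[
\Lambda:=1+\log\frac1\delta+\log^+\frac1g\ \text{ on }\D,\qquad\Lambda:=\log^+\frac1w\ \text{ on }\T.
\]

\begin{thm}\label{T:Harmonic}
Let $\nu$ have order $s>2$, with $g$ positive and continuous in $\D$, and let $0<t<s$. A Borel set $F\subset\T$ satisfies $\LL^t(\mu|F)\subset\Po^t(\mu)$ if and only if
\[
\int_{\partial\Omega}\Lambda\,d\omega_\Omega=\infty
\]
for every domain $\Omega\subset\D$ with $\omega_\Omega(F)>0$.
\end{thm}

Harmonic measures of auxiliary domains are a standard tool in this subject, see \cite{Kh,Vo,Br}. The theorem says that they are the only obstruction to splitting, whatever the shape and the rate of decay of the weight.

\subsubsection{Carleson sets}
For weights of moderate variation, the domains can be eliminated. Suppose that $g$ is positive and bounded, and that for some $\theta<1$ we have
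\begin{align}
\Lambda(\zeta)&\le C\Lambda(z),&&|\zeta-z|\le\delta(z)/2,\tag{D1}\\
\Lambda(r\xi)&\le C\Big(\frac{1-r}{1-r'}\Big)^{\theta}\Lambda(r'\xi),&&0\le r\le r'<1,\ \xi\in\T.\tag{D2}
\end{align}
For an arc $I$ with midpoint $\xi_I$, put $z_I:=(1-|I|)\xi_I$ and $h(I):=|I|\Lambda(z_I)$. This gauge depends on the position of the arc as well as on its length. We call $E\subset\T$ an \emph{$h$-Carleson set} if $\T\setminus E$ is a countable union of arcs $I_k$ with $\sum_kh(I_k)<\infty$.

\begin{thm}\label{T:Carleson}
Assume \textup{(D1)} and \textup{(D2)}, and let $0<t<\infty$. A Borel set $F\subset\T$ satisfies $\LL^t(\mu|F)\subset\Po^t(\mu)$ if and only if
\[
\int_E\log w\,dm=-\infty
\]
for every $h$-Carleson set $E$ with $|E\cap F|>0$.
\end{thm}

The radial weights $\delta^{a-1}$, $a>0$, and $\exp(-\epsilon\delta^{\alpha-1})$, $0<\alpha<1$, give the two corollaries in \cite{BM}. For $\exp(-1/\delta)$, the $h$-Carleson sets are finite unions of arcs, and we recover the condition of \cite{Ma1}.

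\section{Duality theorem}\label{S:Duality}

\subsection{Entropy and subharmonic functions}
We use the Gibbs variational principle \cite[Lemma 6.2.13]{DZ}. It says that
\begin{equation}\label{E:Gibbs}
\int v\,d\omega\le H(\omega|\mu)+\log\int e^v\,d\mu
\end{equation}
for Borel functions $v$ bounded above or below, and that $H(\omega|\mu)$ is the least constant for which \eqref{E:Gibbs} holds for all continuous $v$. In particular, $\E(\mu,\lambda)\ge-\log\mu(\cD)$.

\begin{lem}\label{L:Minimax}
For every non-zero finite measure $\mu$ on $\cD$,
\[
\E(\mu,\lambda)=\sup\Big\{u(\lambda):\ u\in\Su,\ \int e^u\,d\mu=1\Big\}.
\]
\end{lem}

\begin{proof}
Let $S$ be the supremum. By \eqref{E:Gibbs} we have $S\le\E(\mu,\lambda)$, so we may assume that $S<\infty$. In the space of real continuous functions on $\cD$, consider the convex cone and the open convex set
\begin{align*}
\mathcal K&=\{v:\ v\ge u-u(\lambda)\text{ for some }u\in\Su\},\\
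\mathcal O&=\Big\{v:\ \log\int e^v\,d\mu<-S\Big\}.
\end{align*}
They are disjoint by the definition of $S$. Hence there is a non-zero real measure $\omega$ with $\int v\,d\omega\ge0$ on $\mathcal K$ and $\int v\,d\omega\le0$ on $\mathcal O$. The first property shows that $\omega$ is positive and, once normalized, a Jensen measure for $\lambda$. For continuous $v$ and $\epsilon>0$, the function $v-\log\int e^vd\mu-S-\epsilon$ lies in $\mathcal O$. So the second property gives $H(\omega|\mu)\le S$.
\end{proof}

\subsection{From subharmonic to analytic functions}
In the next statement it is essential that the constants do not depend on $\phi$.

\begin{prop}\label{P:Key}
For every $\phi\in\Su$ there is a function $f$, analytic in $\D$ and continuous in $\cD$, with $f(0)=e^{\phi(0)}$ and the following properties.
\begin{enumerate}[(a)]
\item $|f|\le e^\phi$ on $\T$.
\item $\int_{D(z,\delta(z)/2)}|f|^2e^{-2\phi}\,dA\le C\delta(z)^2$ for all $z\in\D$, where $C$ is absolute.
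\item If $1\le p<s\le2$, and $\nu$ is a measure on $\D$ with $\nu(D(z,r))\le C_0r^s$ for all disks, then
\[
\int|f|^pe^{-p\phi}\,d\nu\le C(C_0,s,p).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\phi(0)=0$. Write $\psi=2\phi$ and $\ell(z)=2\log(1/|z|)$.

\textbf{Step 1: construction.} Let $q=(e^\psi-1)/z$, a bounded function which is smooth away from $0$. On the Sobolev space $H^1_0(\D)$ we have $\int|\partial v|^2dA=\frac14\int|\nabla v|^2dA$. Therefore the functional
\[
v\mapsto\int_\D|\partial v+e^{-\psi}q|^2e^\psi\,dA
\]
has a minimizer $b_1\in H^1_0(\D)$. The Euler--Lagrange equation says that $e^\psi\partial b_1+q$ is analytic in $\D$. Thus $\partial b_1$ is bounded near $0$, and so $b_1$ is continuous there. By elliptic regularity, $b_1$ is smooth on $\cD\setminus\{0\}$. Put
\[
b:=b_1-\ell,\qquad k:=e^\psi\partial b=\frac1z+(e^\psi\partial b_1+q),\qquad f:=zk.
\]
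Then $b=0$ on $\T$, and $f$ is analytic in $\D$ and continuous in $\cD$, with $f(0)=1$.

\textbf{Step 2: the maximum principle.} On $\cD\setminus\{0\}$ define
\[
\alpha:=e^\phi|b|,\qquad b^*:=\db b+b\,\db\psi,\qquad\Phi:=e^\psi|\partial b|^2,\qquad\Psi:=e^\psi|b^*|^2.
\]
Note that $|f|e^{-\phi}=|z|\sqrt\Phi$. The equation $\db k=0$ gives $\db(k\bar b)=\Phi$ and $\partial b^*=b\,\partial\db\psi$. Differentiating $\alpha^2=e^\psi b\bar b$, we find
\begin{equation}\label{E:Bochner}
\partial(\alpha^2)=k\bar b+e^\psi b\,\overline{b^*},\qquad
\partial\db(\alpha^2)=\Phi+\Psi+\alpha^2\,\partial\db\psi\ge\Phi+\Psi.
\end{equation}
Where $\alpha>0$, the first identity shows that
\begin{equation}\label{E:Grad}
2|\partial\alpha|^2\le\tfrac12\big(\sqrt\Phi+\sqrt\Psi\big)^2\le\Phi+\Psi,
\end{equation}
and so $2\alpha\,\partial\db\alpha=\partial\db(\alpha^2)-2|\partial\alpha|^2\ge0$. Being continuous and non-negative, $\alpha$ is subharmonic in $\D\setminus\{0\}$. The function $\alpha-\ell$ is bounded near $0$ and vanishes on $\T$. Hence
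\begin{equation}\label{E:Green}
\alpha\le\ell\quad\text{in }\D\setminus\{0\}.
\end{equation}
On $\T$ the tangential derivative of $b$ vanishes, so \eqref{E:Green} gives $\sqrt\Phi=\frac12e^\phi|\partial_rb|\le1$. This is (a).

\textbf{Step 3: the energy below a level.} We claim that
\begin{equation}\label{E:Level}
\int_{\{\alpha<\tau\}}(\Phi+\Psi)\,dA\le2\pi\tau,\qquad\tau>0.
\end{equation}
Let $\chi(x)=x^2$ for $0\le x\le\tau$, and $\chi(x)=2\tau x-\tau^2$ for $x\ge\tau$. Since $\chi$ is convex and increasing, $v=\chi(\alpha)-2\tau\ell$ is subharmonic in $\D\setminus\{0\}$. It is bounded near $0$, so it extends subharmonically to $\D$. Near $\T$ it is smooth, and $\partial_rv=4\tau$ on $\T$. Therefore the positive measure $\Delta v$ has total mass $8\pi\tau$. On $\{\alpha<\tau\}$ we have $\Delta v\ge4(\Phi+\Psi)$ by \eqref{E:Bochner}, and \eqref{E:Level} follows.

\textbf{Step 4: proof of (b).} By \eqref{E:Green} we have $|z|^2\le e^{-\alpha}$, and so
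\[
\int_\D|f|^2e^{-2\phi}\,dA\le\sum_{n\ge0}e^{-n}\int_{\{\alpha<n+1\}}\Phi\,dA\le C.
\]
This settles the case $|z|<1/2$. For $|z|\ge1/2$, take a smooth $\chi\ge0$ which equals $1$ on $D(z,\delta(z)/2)$, is supported in $D(z,3\delta(z)/4)$, and satisfies $\int|\Delta\chi|\,dA\le C$. On its support we have $\alpha\le\ell\le C\delta(z)$. By \eqref{E:Bochner},
\[
\int\chi\,\Phi\,dA\le\int\alpha^2\,\partial\db\chi\,dA\le C\delta(z)^2.
\]

\textbf{Step 5: proof of (c).} Fix a smooth function $\eta$ supported in $(1/2,4)$, with $0\le\eta\le1$ and $\eta=1$ on $[1,2]$. For $\tau>0$ put
\[
W_\tau:=\tau^{-1}\eta(\alpha/\tau)\,k\bar b.
\]
This is a smooth function with compact support in $\D\setminus\{0\}$. Recall that $|k\bar b|=\alpha\sqrt\Phi$ and $\db(k\bar b)=\Phi$. Together with \eqref{E:Grad}, this gives
\[
|W_\tau|^2\le16\,\Phi\,1_{\{\alpha<4\tau\}},\qquad|\db W_\tau|\le C\tau^{-1}(\Phi+\Psi)1_{\{\alpha<4\tau\}}.
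\]
By \eqref{E:Level}, we obtain $\|W_\tau\|_{\LL^2(dA)}\le C\sqrt\tau$ and $\|\db W_\tau\|_{\LL^1(dA)}\le C$. The Cauchy--Pompeiu formula, averaged over the radii up to $r$, yields
\[
|W_\tau(z)|\le\frac{\|W_\tau\|_{\LL^2(dA)}}{r}+\int_{D(z,r)}\frac{|\db W_\tau(\zeta)|}{|\zeta-z|}\,dA(\zeta).
\]
Since $p<s$, we have $\int_{D(\zeta,r)}|z-\zeta|^{-p}d\nu(z)\le Cr^{s-p}$. So Minkowski's inequality gives
\[
\|W_\tau\|_{\LL^p(\nu)}\le C\big(r^{-1}\sqrt\tau+r^{s/p-1}\big).
\]
Choose $r=\min(1,\tau^{1/4})$. The right-hand side is then at most a constant times a positive power of $\tau$ for $\tau\le1$, and at most $C\sqrt\tau$ for $\tau\ge1$.

On $\{\tau\le\alpha\le2\tau\}$ we have $|f|e^{-\phi}=|z|\sqrt\Phi\le e^{-\tau/2}|W_\tau|$. Summing over $\tau=2^n$, $n\in\mathbb Z$, we see that the $\LL^p(\nu)$-norm of $|f|e^{-\phi}1_{\{\alpha>0\}}$ is at most $C(C_0,s,p)$. Finally, at the points where $\alpha=0$ and $f\ne0$ we have $b=0$ and $\nabla b\ne0$. These points lie on countably many smooth arcs, which are $\nu$-null because $s>1$.
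\end{proof}

Covering $\D$ by Whitney disks, we deduce from (b) that
\begin{equation}\label{E:Beta}
\int_\D|f|^2e^{-2\phi}\,\delta^{-\beta'}dA\le C(\beta'),\qquad\beta'<1.
\end{equation}

\subsection{Proof of the duality theorem}

\begin{lem}\label{L:Main}
Let $\nu$ have order $s$, let $0<t<s$ and $\lambda\in\D$. There are $\epsilon,C>0$ such that for every $u\in\Su$ with $\int e^ud\mu\le1$ there is an analytic $f$, continuous in $\cD$, with
\[
f(\lambda)=e^{\epsilon u(\lambda)},\qquad\int|f|^t\,d\mu\le C,\qquad\int|f|e^{-\epsilon u}\,d\mu\le C.
\]
The constants are locally uniform in $\lambda$.
\end{lem}

\begin{proof}
An automorphism of $\D$ which moves $\lambda$ to $0$ preserves the order of $\nu$, with constants locally uniform in $\lambda$. So we assume that $\lambda=0$, and we take $f$ from Proposition~\ref{P:Key} with $\phi=\epsilon u$.

\textbf{Case 1: $s\le2$.} Choose $p$ with $\max(t,1)<p<s$, and define $\epsilon$ by $t\epsilon=1-t/p$. By (a) and (c) we have $\int|f|^pe^{-p\phi}d\mu\le C$. This implies the last inequality of the lemma, and H\"older's inequality gives
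\[
\int|f|^t\,d\mu\le\Big(\int|f|^pe^{-p\phi}\,d\mu\Big)^{t/p}\Big(\int e^u\,d\mu\Big)^{1-t/p}\le C.
\]

\textbf{Case 2: $s>2$.} The last inequality of the lemma follows from (a) and \eqref{E:Beta}. For the other one we may assume that $t\ge2$. Put $\gamma=s-2$. For $z$ with $g(z)>0$, let $D_z$ be the disk of center $z$ and radius $r=c\,\delta(z)g(z)^{1/\gamma}$. After decreasing $c$, we have $r\le\delta(z)/2$. By subharmonicity, Jensen's inequality and Definition~\ref{D:Order},
\begin{equation}\label{E:Pointwise}
u(z)\le\frac1{\pi r^2}\int_{D_z}u\,dA\le\log\frac1{\pi r^2c\,(\delta(z)g(z))^K}\le K_1\Lambda(z),
\end{equation}
where $K_1$ depends only on $\nu$. Now average the identity $\log|f|=\phi+\frac12\log(|f|^2e^{-2\phi})$ over $D_z$. Using \eqref{E:Pointwise}, Jensen's inequality and (b), we get
\[
|f(z)|\le C\,\frac{\delta(z)}{r}\,e^{\epsilon K_1\Lambda(z)}\le Cg(z)^{-1/\gamma}e^{\epsilon K_1\Lambda(z)}.
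\]
Since $e^\Lambda\le C/(\delta g)$, it follows that
\[
|f|^tg=|f|^2e^{-2\phi}\cdot|f|^{t-2}e^{2\phi}g\le C|f|^2e^{-2\phi}\,g^{1-(t-2)/\gamma-t\epsilon K_1}\,\delta^{-t\epsilon K_1}.
\]
We have $t-2<\gamma$. So we can choose $\epsilon\le1/t$ so small that the exponent of $g$ is positive and $\beta+t\epsilon K_1<1$. Then \eqref{E:Beta} bounds $\int|f|^td\nu$. On $\T$, part (a) gives $|f|^t\le1+e^u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Duality}]
If $p$ is a polynomial and $\omega$ is a Jensen measure for $\lambda$, then \eqref{E:Gibbs} with $v=t\log|p|$ gives
\begin{equation}\label{E:Easy}
|p(\lambda)|^t\le e^{H(\omega|\mu)}\int|p|^t\,d\mu.
\end{equation}
This proves the lower bound, for any measure $\mu$. The function $f$ in Lemma~\ref{L:Main} is a uniform limit of polynomials. Hence $\Ch_t(\mu,\lambda)\le Ce^{-t\epsilon u(\lambda)}$ whenever $u\in\Su$ and $\int e^ud\mu=1$. By Lemma~\ref{L:Minimax}, the upper bound holds with $\kappa=t\epsilon$. For $s\le2$ this is $1-t/p$, where $p$ is as close to $s$ as we wish.
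\end{proof}

\section{Thomson decomposition}\label{S:Thomson}

\subsection{A uniqueness property of the pieces}
A point is an \emph{analytic bounded point evaluation} if the evaluations of polynomials are uniformly bounded in a neighbourhood of it. On the open set of such points, each $f\in\Po^t(\mu)$ defines an analytic function $\hat f$, which agrees there with $f$ almost everywhere with respect to $\mu$. We need two known results, both for $1\le t<\infty$.

\begin{thomson}[\cite{Th91}]
Every compactly supported finite measure $\mu$ admits a decomposition \eqref{E:Thomson} with the following properties for $j\ge1$. The space $\Po^t(\mu|B_j)$ contains no non-trivial indicator function. Its analytic bounded point evaluations form a simply connected domain $U_j$. The map $f\mapsto\hat f$ is an isometric algebra isomorphism and a weak$^*$ homeomorphism of $\Po^t(\mu|B_j)\cap\LL^\infty(\mu|B_j)$ onto $H^\infty(U_j)$.
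\end{thomson}

\begin{ars}[\cite{ARS}]
Let $\sigma$ be a finite measure on $\cD$. Suppose that $\Po^t(\sigma)$ contains no non-trivial indicator function, and that its set of analytic bounded point evaluations is $\D$. Then $\sigma|\T\ll m$, and for each $f\in\Po^t(\sigma)$ the non-tangential limit of $\hat f$ equals $f$ at $\sigma$-almost every point of $\T$.
\end{ars}

The following consequence is obtained by a standard change of variables.

\begin{lem}\label{L:Unique}
Suppose that $\mu$ has no atoms and $j\ge1$. If $f\in\Po^t(\mu|B_j)$ vanishes on a subset of $B_j$ of positive $\mu$-measure, then $\hat f\equiv0$ in $U_j$.
\end{lem}

\begin{proof}
Let $\varphi$ map $U_j$ conformally onto $\D$, let $\varphi_*$ be the corresponding element of $\Po^t(\mu|B_j)$, and let $\sigma$ be the image of $\mu|B_j$ under $\varphi_*$. The polynomials in $\varphi$ are weak$^*$ dense in $H^\infty(U_j)$. Hence $q\mapsto q\circ\varphi_*$ maps $\Po^t(\sigma)$ isometrically onto $\Po^t(\mu|B_j)$. It follows that $\sigma$ satisfies the hypotheses of the Aleman--Richter--Sundberg theorem, and that $f=q\circ\varphi_*$ and $\hat f=\hat q\circ\varphi$ for some $q\in\Po^t(\sigma)$.

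For $a\in\D$, the function $z-\varphi^{-1}(a)$ is a multiple of $\varphi-a$ in $H^\infty(U_j)$. So, up to a $\mu$-null set, $\varphi_*$ takes the value $a$ only at $\varphi^{-1}(a)$. Thus $\sigma$ has no atoms in $\D$. Now $q$ vanishes on a set of positive $\sigma$-measure. Therefore $\hat q$ either has uncountably many zeros in $\D$, or has non-tangential limit $0$ on a set of positive length. In both cases $\hat q\equiv0$, in the second by the Luzin--Privalov theorem.
\end{proof}

\subsection{Identification of the pieces}
For a Borel set $F$ and $N>0$, put $d\mu_N:=e^{N1_F}d\mu$. Then
\[
H(\omega|\mu_N)=H(\omega|\mu)-N\omega(F),
\]
and consequently
\begin{equation}\label{E:Tilt}
\inf_N\E(\mu_N,\lambda)>-\infty\iff\omega(F)=0\ \text{ for all }\omega\in\J(\mu,\lambda).
\end{equation}

\begin{lem}\label{L:Charge}
Let $\nu$ have order $s$, and consider the decomposition \eqref{E:Thomson} for an exponent $t\in(1,s)$. If $j\ge1$, $\mu(F\cap B_j)>0$ and $\lambda\in U_j$, then some $\omega\in\J(\mu,\lambda)$ charges $F$.
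\end{lem}

\begin{proof}
Note that $U_j\subset\D$, and that $\mu$ has no atoms. Suppose that no such $\omega$ exists. By \eqref{E:Tilt} and Lemma~\ref{L:Minimax}, there are $u_N\in\Su$ with $\int e^{u_N}d\mu_N=1$ and $\inf_Nu_N(\lambda)>-\infty$. In particular,
\[
\int e^{u_N}\,d\mu\le1,\qquad\int_Fe^{u_N}\,d\mu\le e^{-N}.
\]
Let $f_N$ be the functions given by Lemma~\ref{L:Main}. They are bounded in $\LL^t(\mu)$, and $\inf_Nf_N(\lambda)>0$. On $F$ we have $e^{\epsilon u_N}\to0$ in measure, while $|f_N|e^{-\epsilon u_N}$ is bounded in $\LL^1(\mu)$. So $f_N\to0$ in measure on $F$. Since $t>1$, a subsequence converges weakly in $\Po^t(\mu|B_j)$. Its limit $f$ vanishes on $F\cap B_j$ and satisfies $\hat f(\lambda)\ne0$. This contradicts Lemma~\ref{L:Unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Pieces}]
We begin with necessity. Let $\omega\in\J(\mu,\lambda)$, and suppose that polynomials $p_n$ converge to $1_{\cD\setminus F}$ in $\LL^t(\mu)$. Applying \eqref{E:Easy} to $\mu_N$, we get
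\[
\limsup_n|p_n(\lambda)|^t\le e^{H(\omega|\mu)-N\omega(F)}\mu(\cD)
\]
for every $N$. So $p_n(\lambda)\to0$ if $\omega(F)>0$. In the same way, $1-p_n(\lambda)\to0$ if $\omega(F)<1$. Hence $1_F\in\Po^t(\mu)$ forces $\omega(F)\in\{0,1\}$, which is the necessity in (ii). As $\omega$ has no atoms, every set which it charges has a subset $F'$ with $0<\omega(F')<1$. This gives the necessity in (i).

For sufficiency we may assume that $1<t<s$. Indeed, $\Po^t(\mu)$ grows when $t$ decreases, and bounded functions are dense in every $\LL^t(\mu|F)$. If no $\omega\in\J(\mu)$ charges $F$, then Lemma~\ref{L:Charge} shows that $F\subset B_0$ up to a $\mu$-null set. This proves (i).

Suppose next that $\omega(F)\in\{0,1\}$ for all $\omega\in\J(\mu)$. If some $B_j$ with $j\ge1$ met both $F$ and its complement in positive measure, then for $\lambda\in U_j$ Lemma~\ref{L:Charge} would give two members of $\J(\mu,\lambda)$, one charging each of these sets. Their average would belong to $\J(\mu,\lambda)$ and satisfy $0<\omega(F)<1$. So, up to a null set, $F$ is the union of a subset of $B_0$ and some of the other pieces. Hence $1_F\in\Po^t(\mu)$.
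\end{proof}

\section{Harmonic measure and Carleson sets}\label{S:Harmonic}

In this section $\nu$ has order $s>2$, and $F\subset\T$ is a Borel set. We write $P_z$ for the Poisson kernel and $P[R]$ for the Poisson integral of $R$.

\subsection{Removing the entropy}
Let $\omega$ be a Jensen measure for $\lambda$. It reproduces the Poisson integrals of continuous functions, and therefore
\begin{equation}\label{E:Density}
d\omega|\T=\rho\,dm,\qquad\rho=P_\lambda-\int_\D P_z\,d\omega(z)\le P_\lambda.
\end{equation}
Equivalently, for every bounded Borel function $R$ on $\T$,
\begin{equation}\label{E:Sweep}
P[R](\lambda)=\int_\D P[R]\,d\omega+\int_\T R\,d\omega.
\end{equation}

\begin{lem}\label{L:Cost}
Every $\omega\in\J(\mu,\lambda)$ satisfies $\int\Lambda\,d\omega<\infty$. Conversely, if a Jensen measure $\omega$ for $\lambda$ charges $F$ and satisfies $\int\Lambda\,d\omega<\infty$, then some member of $\J(\mu,\lambda)$ charges $F$.
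\end{lem}

\begin{proof}
For $0<a<1-\beta$ we have $\int e^{a\Lambda}d\mu<\infty$, so the first claim follows from \eqref{E:Gibbs}. For the second, let $u\in\Su$ and $\int e^ud\mu_N=1$. By \eqref{E:Pointwise} we have $u\le K_1\Lambda$ in $\D$. On $\T$, the inequality $x\le e^x$ gives
\[
u+N1_F\le\Lambda+we^{u+N1_F}.
\]
Integrating, and using \eqref{E:Density} for the last term, we obtain
\[
u(\lambda)\le\int u\,d\omega\le(K_1+1)\int\Lambda\,d\omega+\|P_\lambda\|_\infty-N\omega(F).
\]
By Lemma~\ref{L:Minimax}, $\E(\mu_N,\lambda)\to-\infty$. Now apply \eqref{E:Tilt}.
\end{proof}

\subsection{Construction of a domain}
The facts from potential theory used below can be found in \cite{Ra}.

\begin{proof}[Proof of Theorem~\ref{T:Harmonic}]
Harmonic measures are Jensen measures. So the condition is necessary, by Lemma~\ref{L:Cost} and Theorem~\ref{T:Pieces}.

Conversely, suppose that $\LL^t(\mu|F)\not\subset\Po^t(\mu)$. By Theorem~\ref{T:Pieces} we may take $t>1$. Since $g$ is locally bounded below, the elements of $\Po^t(\mu)$ are analytic in $\D$. Applied to the functions $1_{B_j}$, this shows that $\D$ lies in one piece, say $B_1$, and that $U_1=\D$. The domains $U_j$ are pairwise disjoint, so there are no further analytic pieces, and $\mu(F\cap B_1)>0$. By Lemmas~\ref{L:Charge} and \ref{L:Cost}, every $\lambda\in\D$ has a Jensen measure $\omega$ with
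\begin{equation}\label{E:Good}
\omega(F)>0,\qquad\int\Lambda\,d\omega<\infty.
\end{equation}

For positive integers $N$ and $n$, put $R_{N,n}=\min(\Lambda,n)-N1_F$ on $\T$. Let $u_{N,n}$ be the largest subharmonic minorant in $\D$ of the continuous function $\min(\Lambda,P[R_{N,n}])$. We have $u_{N,n}\ge-N$. Since $\Lambda\ge n$ near $\T$, we also have, for a large $A=A(n)$,
\[
P[R_{N,n}]+A\log|z|\le u_{N,n}\le P[R_{N,n}].
\]
The function $u_{N,n}$ is harmonic in the open set $\{u_{N,n}<\Lambda\}$. This follows by Poisson modification if $u_{N,n}<P[R_{N,n}]$ everywhere, and otherwise these two functions coincide by the maximum principle. So the Riesz measure of $u_{N,n}$ lives on the closed set where $u_{N,n}=\Lambda$, and $u_{N,n}$ is continuous by the continuity principle. Thus $u_{N,n}-P[R_{N,n}]$ is subharmonic, continuous in $\cD$, and zero on $\T$. With \eqref{E:Sweep}, this gives
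\begin{equation}\label{E:Stop}
u_{N,n}(\lambda)\le\int_\D u_{N,n}\,d\omega+\int_\T R_{N,n}\,d\omega
\end{equation}
for every Jensen measure $\omega$ for $\lambda$. Equality holds if $\omega$ is the harmonic measure of a domain in which $u_{N,n}$ is harmonic.

As $n\to\infty$, the functions $u_{N,n}$ increase to a limit $u_N\le\Lambda$. Its upper semicontinuous regularization $u_N^*\le\Lambda$ agrees with $u_N$ outside a polar set. Choose $\lambda$ outside all these polar sets, and $\omega$ as in \eqref{E:Good}. By \eqref{E:Stop}, we can fix $N$ so large that
\[
u_N^*(\lambda)=u_N(\lambda)\le\int\Lambda\,d\omega-N\omega(F)<0.
\]
Let $\Omega$ be the component of the open set $\{u_N^*<\Lambda\}$ which contains $\lambda$. All the functions $u_{N,n}$ are harmonic in $\Omega$. On $\partial\Omega\cap\D$ we have $u_N=\Lambda$ outside a polar set, hence almost everywhere for $\omega_\Omega$. The case of equality in \eqref{E:Stop} and monotone convergence give
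\[
\int\Lambda\,d\omega_\Omega-N\omega_\Omega(F)=u_N(\lambda)<0.
\]
So $\omega_\Omega(F)>0$ and $\int\Lambda\,d\omega_\Omega<\infty$.
\end{proof}

\subsection{Carleson sets}

\begin{proof}[Proof of Theorem~\ref{T:Carleson}]
By (D1), the measure $\nu$ has every order $s>2$. Also by (D1), there is $K>0$ such that
\begin{equation}\label{E:Chain}
\Lambda(\zeta)\le Ce^{K\varrho(z,\zeta)}\Lambda(z),\qquad z,\zeta\in\D,
\end{equation}
where $\varrho$ is the hyperbolic distance. In view of Theorem~\ref{T:Pieces} and Lemma~\ref{L:Cost}, we have to show that a Jensen measure satisfying \eqref{E:Good} exists if and only if there is an $h$-Carleson set $E$ with $|E\cap F|>0$ and $\int_E\Lambda\,dm<\infty$.

\textbf{From a Jensen measure to a set.} Let $\rho$ be as in \eqref{E:Density}. Choose $a>0$ such that $F_a=F\cap\{\rho>3a\}$ has positive length. For $r<1$ write $\rho=\rho_r-\pi_r$, where $\pi_r=\int_{r<|z|<1}P_z\,d\omega(z)$. The function $\rho_r\ge\rho$ is continuous. So there is a finite union of arcs $V$ with $\{\rho_r\ge3a\}\subset V\subset\{\rho_r>2a\}$.

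For a dyadic arc $I$, put $e(z,I)=\delta(z)/|I|$ if $|I|\ge\delta(z)$ and $z/|z|\in3I$, and $e(z,I)=0$ otherwise. Given $\xi\in\T$, the smallest $I\ni\xi$ with $e(z,I)>0$ has $|I|\le C|\xi-z|$. Hence $P_z\le C_1\sum_Ie(z,I)|I|^{-1}1_I$, and therefore
\[
\pi_r\le Q:=\sum_Iq(I)1_I,\qquad q(I):=\frac{C_1}{|I|}\int_{r<|z|<1}e(z,I)\,d\omega(z).
\]
For fixed $z$, boundedly many arcs of each length have $e(z,I)>0$. For these, $\Lambda(z_I)\le C(|I|/\delta(z))^\theta\Lambda(z)$ by \eqref{E:Chain} and (D2). Summing geometric series, we get
\[
\int_\T Q\,dm\le C\omega(\{r<|z|<1\}),\qquad\sum_Iq(I)h(I)\le C\int\Lambda\,d\omega<\infty.
\]
Fix $r$ so close to $1$ that $|\{Q>a/2\}|<|F_a|$. For $x>0$, let $\mathcal I_x$ consist of the dyadic arcs $I$ with
\[
\sum_{J\supsetneq I}q(J)\le x<\sum_{J\supseteq I}q(J).
\]
Their union is $\{Q>x\}$, and
\[
\int_0^\infty\sum_{I\in\mathcal I_x}h(I)\,dx=\sum_Iq(I)h(I)<\infty.
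\]
So for some $x\in(a/2,a)$ the set $E=V\cap\{Q\le x\}$ is an $h$-Carleson set. It meets $F_a$ in positive length. On $E$ we have $\rho\ge a$, whence $a\int_E\Lambda\,dm\le\int\Lambda\,d\omega<\infty$.

\textbf{From a set to a Jensen measure.} Fix $L>\max(K,2)$. For an arc with $|I|\le1/(2L)$, let
\[
S_I:=\{z\in\D:\ P[1_I](z)\ge1/L\}.
\]
This set lies within distance $C|I|$ of $I$ and does not contain $0$. Let $\omega_I$ be the harmonic measure of $\D\setminus S_I$ at $0$. We claim that
\begin{equation}\label{E:Lune}
\int_\D\Lambda\,d\omega_I\le Ch(I).
\end{equation}
Let $T$ be the M\"obius map of $\D$ onto the upper half-plane which sends $I$ to the negative axis and $0$ to $e^{i\pi|I|}$. Then $P[1_I]=\pi^{-1}\arg T$, so $T^L$ maps $\D\setminus S_I$ conformally onto the upper half-plane. Parametrize $\partial S_I\cap\D$ by $T^L=-x$, $x>0$. The Poisson kernel of the half-plane shows that $d\omega_I\le L|I|(1+x^2)^{-1}dx$ on this curve. The point $T(z_I)$ lies at a bounded hyperbolic distance from $i$. So the point with parameter $x$ is at distance at most $C+|\log x|/L$ from $z_I$. By \eqref{E:Chain}, the value of $\Lambda$ there is at most $C\Lambda(z_I)\max(x,1/x)^{K/L}$. Since $K<L$, this proves \eqref{E:Lune}.

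Now let $E=\T\setminus\bigcup_kI_k$ be an $h$-Carleson set with $|E\cap F|=2a>0$ and $\int_E\Lambda\,dm<\infty$. Since $h(I)\ge|I|$, there is $k_0$ with $L\sum_{k>k_0}|I_k|<a/2$. Take a compact set $F_0\subset E\cap F$ with $|F_0|\ge a$ which is disjoint from the closures of $I_1,\dots,I_{k_0}$. Subdivide these $k_0$ arcs into finitely many arcs $I$, so short that $|I|\le1/(2L)$ and $P[1_{F_0}]\le a/4$ on $S_I$. Together with the arcs $I_k$, $k>k_0$, they form a family $\mathcal I$ with $\sum_{I\in\mathcal I}h(I)<\infty$.

The sets $S_I$, $I\in\mathcal I$, are locally finite in $\D$. Let $\Omega$ be the component of $\D\setminus\bigcup_{I\in\mathcal I}S_I$ which contains $0$. Its harmonic measure at $0$ satisfies $\omega_\Omega\le\omega_I$ on $\partial S_I\cap\D$, and $\omega_\Omega\le m|E$ on $\T$. So $\int\Lambda\,d\omega_\Omega<\infty$ by \eqref{E:Lune}. Formula \eqref{E:Sweep} with $R=1_I$ gives $\omega_\Omega(S_I)\le L|I|$. With $R=1_{F_0}$ it then gives
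\[
\omega_\Omega(F_0)=|F_0|-\int_\D P[1_{F_0}]\,d\omega_\Omega\ge a-\frac a4-\frac a2>0.\qedhere
\]
\end{proof}

\section{The critical exponent}\label{S:Sharp}

We place tiny disks at the zeros of a lacunary product. Analytic functions can vanish at the centers only to integer order, while subharmonic functions are free to use fractional masses. At $t=s$ this difference decides the outcome.

\begin{proof}[Proof of Theorem~\ref{T:Sharp}]
\textbf{The measure.} Put $N_j=2^{j^2}$, $M_j=N_j^2$, $r_j=e^{-1/N_j}$, and
\[
Q_j(z)=1-(z/r_j)^{M_j},\qquad\rho_j=(r_{j-1}/r_j)^{M_{j-1}}=\exp\big(-(1-2^{1-2j})N_{j-1}\big).
\]
We use only the indices $j\ge j_0$, where $j_0$ is large. Let $X_j$ be the union of the $M_j$ open disks of radius $\rho_j$ centered at the zeros of $Q_j$, and let $X=\bigcup_jX_j$. The disks lie in $\D$, and each disk of $X_j$ is at distance more than $2/M_j$ from all other disks of $X$. Define
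\[
d\nu=\begin{cases}\sum_j\rho_j^{s-2}1_{X_j}\,dA,&s\le2,\\[2pt]\operatorname{dist}(z,\mathbb C\setminus X)^{s-2}\,dA,&s>2.\end{cases}
\]
On each disk of $X_j$ the density is radial about the center, and the mass is a fixed multiple of $\rho_j^s$.

For $s>2$ the density is the $(s-2)$-th power of a Lipschitz function, so $\nu$ has order $s$. For $s\le2$, consider a disk $D$ of radius $r$. If it meets some $X_j$ with $rM_j\le1$, then it meets only one disk of $X$, and $\nu(D)\le\pi r^s$. Otherwise $\nu(D\cap X_j)\le CrM_j\rho_j^s\le Cr^s(M_j\rho_j)^s$ for all $j$, and these bounds sum to $Cr^s$. So $\nu$ has order $s$ in this case too.

We record the following estimates, valid for large $j_0$:
\begin{equation}\label{E:Q}
\begin{aligned}
|Q_j-1|&\le e^{-N_j}&&\text{on }X_i,\ i<j,\\
\log|Q_j|&\le\log(4M_j\rho_j)\le-(1-2^{-j})N_{j-1}&&\text{on }X_j,\\
\log|Q_j|&\le N_j+1&&\text{on }\D.
\end{aligned}
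\end{equation}

\textbf{The origin is a bounded point evaluation for $t=s$.} Let $\Pi_n=Q_{j_0}\cdots Q_n$, and let $a$ be a zero of $Q_j$, $j\le n$. Then $|aQ_j'(a)|=M_j$. For $i>j$ we have $|Q_i(a)|\ge1-e^{-N_i}$, and for $i<j$ we have $|Q_i(a)|\ge\rho_{i+1}^{-1}-1\ge1$. Hence $|a\Pi_n'(a)|\ge cM_j/\rho_j$, with $c>0$ independent of $j$ and $n$.

If $p$ is a polynomial and $n$ is large, then the residues of $p/(z\Pi_n)$ sum to zero. The sub-mean value property gives $\rho_j^s|p(a)|^s\le C\int_{D(a,\rho_j)}|p|^sd\nu$. With $s'=s/(s-1)$, H\"older's inequality now yields
\[
|p(0)|\le C\sum_j\sum_{Q_j(a)=0}\frac{\rho_j|p(a)|}{M_j}\le C\Big(\sum_jM_j^{1-s'}\Big)^{1/s'}\|p\|_{\LL^s(\nu)}.
\]
The series converges, so $\Ch_s(\nu,0)>0$.

\textbf{The origin has no Jensen measure of finite entropy.} Suppose that $\omega\in\J(\nu,0)$. Put $y_j=\sum_{i\ge j}\omega(X_i)$ and $x_j=N_{j-1}y_j$. The function $v=\sum_jN_{j-1}1_{X_j}$ satisfies
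\[
\int e^v\,d\nu\le C\sum_jM_j\rho_j^se^{N_{j-1}}<\infty,
\]
because $s>1$. By \eqref{E:Gibbs} we get $\sum_jN_{j-1}\omega(X_j)<\infty$, and therefore $x_j\to0$.

On the other hand, $0=\log|Q_j(0)|\le\int\log|Q_j|\,d\omega$. By \eqref{E:Q}, this gives
\[
0\le e^{-N_j}-(1-2^{-j})N_{j-1}(y_j-y_{j+1})+(N_j+1)y_{j+1}.
\]
Since $N_{j-1}+1\le2^{-j}N_j$, it follows that
\[
x_{j+1}\ge\frac{1-2^{-j}}{1+2^{-j}}\,x_j-e^{-N_j}.
\]
As $x_{j_0}=N_{j_0-1}$ and $j_0$ is large, iteration gives $x_j\ge\frac12N_{j_0-1}-1>0$ for all $j$. This contradiction shows that $\E(\nu,0)=\infty$.
\end{proof}

\end{document}
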